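\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ga}{\gamma}
\newcommand{\U}{\mathrm U}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\ord}{\operatorname{ord}}
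\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Frac}{\operatorname{Frac}}

\title{Finite-dimensionality and Kudla's modularity conjecture for unitary Shimura varieties of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Hecke-stable spaces of formal Fourier series that satisfy a finiteness condition consist of Hermitian quasimodular forms, in every genus and over every CM field. We apply this to special cycles of arbitrary codimension on unitary Shimura varieties of arbitrary signature. When the Hermitian space is positive definite at some real place, we prove Kudla's modularity conjecture in continuous \'etale cohomology. We also show that the conjecture in Chow groups then follows from the finite-dimensionality of motives in the sense of Kimura and O'Sullivan.
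\end{abstract}

\section{Introduction}

A generating series of algebraic cycles is at first only a formal Fourier series, and its convergence is a separate problem. Bruinier--Raum \cite{BR} solved this problem for symmetric formal Fourier--Jacobi series on the Siegel modular group. Xia \cite{Xia} treated Hermitian modular groups over the norm-Euclidean imaginary quadratic fields, and Raum \cite{Raum} recently treated all CM fields; see also Pollack \cite{Pol}. These theorems assume that the Fourier--Jacobi coefficients are Jacobi forms. They carry modularity from genus $1$ to higher genus, and say nothing about genus $1$ itself.

This suffices for Kudla's conjecture when the special cycles of genus $1$ are divisors. In the remaining signatures there are no Borcherds products to start from, and the conjecture is open already in genus $1$; see \cite[Section 2.2]{GT}. In this paper we prove a convergence theorem that needs no Jacobi forms and holds in every genus, and we apply it to these signatures.

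\subsection{The modularity result}

Let $E/F$ be a CM extension and $G=\mathrm{SU}(g,g)(F)$. A \emph{formal modular form} of weight $k$ consists of a formal Fourier expansion at each zero-dimensional cusp of some congruence subgroup. No condition relates inequivalent cusps. The group $G$ acts on the space $\FM_k$ of these objects, which contains the spaces $S_k\subseteq M_k$ of cusp forms and modular forms of all levels. A \emph{quasimodular form} is the holomorphic part of a nearly holomorphic modular form. Precise definitions are given in Section~\ref{sec:formal}.

\begin{theorem}\label{thm:A}
There is an integer $l_0=l_0(E,g)$ with the following property. Let $\Pi\subseteq\FM_k$ be a $G$-stable subspace and $l\ge l_0$. Assume that $(\Pi\cdot S_l)^\Gamma$ is finite-dimensional for every congruence subgroup $\Gamma$. Then every element of $\Pi$ converges absolutely and is a quasimodular form.
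\end{theorem}

\begin{remark}
The derivative of an elliptic modular form shows that ``quasimodular'' cannot be replaced by ``modular''. In contrast to \cite{BR,Xia,Raum}, no asymptotic bound for the dimensions is needed. A question of the same flavor, about multiplicative power series, was studied by Larsen \cite{Lar}.
\end{remark}

\subsection{Application: The unitary Kudla conjecture in arbitrary signature}

Fix integers $r_\sigma\ge0$, one for each real place $\sigma$ of $F$, with $r=\sum r_\sigma\ge1$. Throughout, $V$ denotes a Hermitian space over $E$ of some dimension $n$, with signature $(n-r_\sigma,r_\sigma)$ at $\sigma$. The Shimura varieties $X_K$ of $\U(V)$ carry special cycles $Z(T,\varphi)$ of codimension $gr$, indexed by Hermitian $g\times g$ matrices $T$ and Schwartz functions $\varphi$. Kudla's conjecture \cite{Kud97} asserts that
\[
\Theta(\varphi)=\sum_T Z(T,\varphi)\,q^T
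\]
is a Hermitian modular form of weight $n$ with values in the Chow group.

Kudla--Millson \cite{KM} proved the analogue in Betti cohomology. For $r=1$ the conjecture holds by Liu \cite{Liu} and Raum \cite{Raum}, who built on \cite{Bor,Zha,YZZ,BR,Xia}. For spaces of real rank at most one at each place, Maeda \cite{Mae} obtained results under the Bloch--Beilinson conjecture on the injectivity of Abel--Jacobi maps. Kudla \cite{Kud19} used the same conjecture in the orthogonal case, where it supplies the infinitely many rational equivalences that modularity requires.

We show that far less is needed. A \emph{relation} on $X_K$ is a finite sum $\sum_{t\gg0}Z(t,\varphi_t)$ of special cycles of genus $1$ that is nonzero as a cycle but rationally equivalent to zero.

\begin{theorem}\label{thm:B}
For fixed $E$ and $(r_\sigma)_\sigma$, the following are equivalent.
\begin{enumerate}
\item There are spaces $V$ of arbitrarily large dimension for which some $X_K$ carries a relation.
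\item For all $V$, $g$ and $\varphi$, the classes $Z(T,\varphi)$ span a finite-dimensional subspace of the Chow group.
\item For all $V$, $g$ and $\varphi$, the series $\Theta(\varphi)$ is a quasimodular form with values in a finite-dimensional subspace of the Chow group.
\end{enumerate}
\end{theorem}

In particular, convergence in all codimensions follows from the conjecture that Chow groups over number fields have finite rank. Our main application removes the prefix ``quasi''. Its hypothesis makes all the varieties $X_K$ projective.

\begin{theorem}\label{thm:C}
Assume that $r_\sigma=0$ for at least one $\sigma$.
\begin{enumerate}
\item Kudla's conjecture holds in continuous $\ell$-adic \'etale cohomology, for all $V$ and $g$.
\item If the Chow motives of the varieties $X_K$ are finite-dimensional in the sense of Kimura and O'Sullivan \cite{Kim}, then Kudla's conjecture holds in Chow groups, for all $V$ and $g$.
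\end{enumerate}
\end{theorem}

\begin{remark}
We do not construct a relation when $r\ge2$, so the conjecture in Chow groups remains conditional there. A more precise version of Theorem~\ref{thm:C} is Theorem~\ref{thm:N}. For $r=1$ its hypothesis holds unconditionally. This gives a new proof of the theorem of Liu and Raum for $F\ne\Q$, which uses neither Borcherds products nor Kudla--Millson theory.
\end{remark}

\subsection{Structure of the proof}

The argument has three parts.

In Section~\ref{sec:rigid} we prove Theorem~\ref{thm:A}. A theorem of Koll\'ar shows that $\Pi$ has finite rank over the field of modular functions. We find a full set of translation-equivariant expansions of $\Pi$. They satisfy a Mahler equation and hence converge. The Bruhat decomposition then determines their transformation law.

In Section~\ref{sec:one} we work in genus $1$. We show that one linear condition on $\Pi\cdot S_l$ bounds the vanishing order on $\Pi$, uniformly in the level.

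In Section~\ref{sec:app} we use the Weil representation to turn a relation into such a condition. Reduction theory then gives finite-dimensionality in every genus. Finally, we exclude the non-holomorphic terms by means of their Hecke eigenvalues.

\section{Hermitian modular forms and formal modular forms}\label{sec:formal}

This section fixes notation. It also records some properties of cusp forms of a fixed weight that hold at all levels simultaneously.

\subsection{Hermitian modular groups}

Let $d=[F:\Q]$, and fix a complex embedding of $E$ above each real place of $F$. Let $G$ be the group of $\ga=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\SL_{2g}(E)$ with $\ga^*w\ga=w$, where $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let $G(\cO)$ be its subgroup of integral matrices. For $g=1$ we have $G=\SL_2(F)$.

The group $G$ acts on the product $\HH$ of $d$ Hermitian upper half spaces of degree $g$, which has dimension $N=dg^2$. The slash action $|_k$ is formed with $\prod_\sigma\det(C_\sigma\tau_\sigma+D_\sigma)^{-k}$. Put $\cT=\mathrm{Herm}_g(E)$. The Siegel parabolic subgroup $P$ is generated by
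\[
u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}\quad(b\in\cT),\qquad
\rot(A)=\begin{pmatrix}A&0\\0&A^{*-1}\end{pmatrix}\quad(\det A\in F^\times).
\]

\subsection{Formal modular forms}

Write $q^T=\exp(2\pi i\sum_\sigma\operatorname{tr}T_\sigma\tau_\sigma)$. Let $R$ be the ring of formal series $\sum c(T)q^T$ supported on the totally positive semidefinite elements of some lattice in $\cT$. It is an integral domain, and $P$ acts on it by $|_k$.

A formal modular form $f\in\FM_k$ is a family $(f_\ga)_{\ga\in G}$ in $R$ such that
\[
f_{\ga p}=f_\ga|_kp\quad(p\in P),\qquad f_{\ga'\ga}=f_\ga\quad(\ga'\in\Gamma)
\]
for some congruence subgroup $\Gamma$. We put $(f|\beta)_\ga=f_{\beta\ga}$. A modular form $s$ is identified with the family of Fourier expansions of the $s|_k\ga$. Then $\bigoplus\FM_k$ is a torsion-free module over $\bigoplus M_k$. We call $f$ \emph{cuspidal} if only totally positive definite $T$ occur in it.

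A nearly holomorphic modular form $\tilde f$ in the sense of Shimura \cite{Shi} has expansions
\[
\tilde f|_k\ga=\sum_T p_{\ga,T}\big((\tau-\tau^*)^{-1}\big)q^T
\]
with polynomials $p_{\ga,T}$ of bounded degree. The family $f_\ga=\sum p_{\ga,T}(0)q^T$ is called a quasimodular form. It determines $\tilde f$.

\subsection{Vanishing orders}\label{ss:ord}

Let $\fa(\ga)$ be the fractional ideal of $E$ generated by the $g\times g$ minors of the first $g$ columns of $\ga$. The \emph{height} of an index $(\ga,T)$ is
\[
h(\ga,T)=\big(\Nm_{F/\Q}(\det T)/\Nm_{E/\Q}\fa(\ga)\big)^{1/dg}.
\]
Up to a constant, $h(\ga,T)^{dg}$ is the covolume with respect to $T$ of the lattice
\[
\Lambda_\ga=\big\{a\in E^g:\ga\big(\begin{smallmatrix}a\\0\end{smallmatrix}\big)\in\cO_E^{2g}\big\}.
\]
The height is invariant under $G(\cO)$ on the left and under $P$ on the right. We let $\ord f$ be the least height of an index with $c(f_\ga;T)\ne0$. By Minkowski's determinant inequality, $\ord(ff')\ge\ord f+\ord f'$.

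By reduction theory, the definite indices of bounded height that occur in $\FM_k^\Gamma$ form finitely many orbits under $\Gamma\times P$. Hence a space of cuspidal elements of $\FM_k^\Gamma$ is finite-dimensional as soon as $\ord$ is bounded on its nonzero elements.

\subsection{Cusp forms of fixed weight and arbitrary level}

Fix a neat congruence subgroup $\Gamma_0\subseteq G(\cO)$. For a normal congruence subgroup $\Gamma\subseteq\Gamma_0$, put $\Tr f=\sum_{\ga\in\Gamma\backslash\Gamma_0}f|\ga$.

\begin{lemma}\label{lem:K}
There are $l_0$ and $\varepsilon>0$ such that the following hold for all $l\ge l_0$ and all such $\Gamma$.
\begin{enumerate}
\item For every $\tau\in\HH$ there are $[\Gamma_0:\Gamma]$ forms $s_i\in S_l^\Gamma$ for which the matrix $\big((s_i|\ga)(\tau)\big)_{i,\,\ga\in\Gamma\backslash\Gamma_0}$ is invertible.
\item Let $a$ be a quotient of modular forms for $\Gamma$. If $\Tr(sa)$ is a cusp form for every $s\in S_l^\Gamma$, then $a$ is a modular form.
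\item If $g=1$, then for every cuspidal $\hat s\in\FM_l^\Gamma$ there is $s\in S_l^\Gamma$ with $\ord(s-\hat s)>\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y^*$ be the Baily--Borel compactification of $\Gamma_0\backslash\HH$, and let $L$ be its ample line bundle of weight $1$. Choose $j$ with $L^j$ very ample. Let $\pi:Y'\to Y^*$ be the map from a smooth projective toroidal compactification of $\Gamma\backslash\HH$. The sheaf $\mathcal C_l=\pi_*K_{Y'}\otimes L^{l-2g}$ has global sections $S_l^\Gamma$.

By Koll\'ar's vanishing theorem \cite[Theorem 2.1]{Kol} and Castelnuovo--Mumford regularity, $\pi_*K_{Y'}\otimes L^{j(N+1)}$ is globally generated. So $\mathcal C_l$ is globally generated for all $l$ beyond a bound independent of $\Gamma$. For $g=1$ we enlarge the bound so that the remaining power of $L$ separates the finitely many cusps of $Y^*$.

Since $\pi$ is \'etale over $\Gamma_0\backslash\HH$, this proves (1). In (2), it follows from (1) that $a$ is holomorphic on $\HH$, and for $N>1$ the Koecher principle finishes the proof. For $N=1$, the trace of $sa$ is cuspidal for every local section $s$ of $\mathcal C_l$. If $a$ had a pole at a cusp, a suitable monomial $s$ at that cusp would give a trace with nonzero constant term.

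For (3), let $\varepsilon$ be the least positive height occurring at level $\Gamma_0$. The part of $\hat s$ of height at most $\varepsilon$ is a finite sum of orbits. It therefore converges, and defines a germ of $\mathcal C_l$ at each cusp $y$ of $Y^*$. Choose $s$ congruent to these germs modulo $\mathfrak m_y\mathcal C_{l,y}$ for all $y$.
\end{proof}

\section{Finite-dimensionality implies quasimodularity}\label{sec:rigid}

The aim of this section is to prove Theorem~\ref{thm:A}. Let $\Pi\ne0$ and $l$ be as there, and put $\cF=(\Pi\cdot S_l)^{\Gamma_0}$. Let $\cM$ be the field of modular functions of all levels, embedded in $\Frac R$ by expansion at $\ga=1$. Put $\cN=\cM\cdot\Pi$. On $\cM$-linear maps $\lambda:\cN\to\Frac R$, the group $P$ acts by
\begin{equation}\label{eq:act}
(\lambda|\ga)(v)=\lambda(v|\ga^{-1})|_k\ga .
\end{equation}
Let $\cL$ be the space of those $\lambda$ that are fixed by all $u(b)$. It is stable under $P$. It contains the expansion map $\epsilon(v)=v_1$, which is fixed by $P$.

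\subsection{Finite rank}

\begin{lemma}\label{lem:rank}
The dimension $\rho=\dim_\cM\cN$ is finite. There are linearly independent $\cM$-linear maps $\lambda_1,\dots,\lambda_\rho:\cN\to\Frac R$ that send $\Pi$ into $R$ and are fixed by all $u(b)\in\Gamma_0$.
\end{lemma}

\begin{proof}
For $v\in\Pi^\Gamma$ and $s\in S_l^\Gamma$, the element $\Tr(sv)=\sum_\ga(s|\ga)(v|\ga)$ lies in $\cF$. By Lemma~\ref{lem:K}(1),
\begin{equation}\label{eq:gen}
v=\sum_i c_i\Tr(s_iv)
\end{equation}
with meromorphic modular forms $c_i$, which can be chosen regular at any given point of $\HH$.

Let $F_1,\dots,F_\rho\in\cF$ be a maximal $\cM$-independent family. Then each element $v$ of $\Pi$ or $\cF$ can be written uniquely as $\sum a_i(v)F_i$, and $a_i(v|\ga)=a_i(v)|\ga$ for $\ga\in\Gamma_0$. Choose a nonzero cusp form $\delta$ for $\Gamma_0$ such that all $\delta a_i(\cF)$ consist of cusp forms. We have $\Tr(s\delta a_i(v))=\delta a_i(\Tr(sv))$. So Lemma~\ref{lem:K}(2) shows that $\delta a_i(v)$ is a modular form for every $v\in\Pi$. Let $\lambda_i(v)$ be its expansion at $\ga=1$.
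\end{proof}

\subsection{Translation-equivariant expansions}

Fix a basis $v_1,\dots,v_\rho\in\Pi$ of $\cN$. Choose a $\Q$-basis $b_1,\dots,b_N$ of $\cT$ consisting of totally positive definite matrices, such that each $u(b_i)$ lies in $\Gamma_0$ and fixes all $v_j$. Let $\Lambda$ be the lattice it spans, let $(T_i)$ be the dual basis for the trace form, and put $x_i=q^{T_i}$. Then
\[
R\subseteq R'=\bigcup_m\C[[x_1^{1/m},\dots,x_N^{1/m}]].
\]

\begin{lemma}\label{lem:frame}
We have $\dim_\C\cL=\rho$, and a basis of $\cL$ is linearly independent over $\Frac R$. Every $\lambda\in\cL$ sends $\Pi$ into $R$.
\end{lemma}

\begin{proof}
Let $\cE$ be the $\C[[x]]$-module of $\cM$-linear maps $\cN\to\Frac R'$ that send $\Pi$ into $R'$ and are fixed by $u(\Lambda)$. Evaluation at the $v_j$ embeds it in $\C[[x]]^\rho$, so it is finitely generated. Let $\cE_m$ consist of the maps whose values on $\Pi$ have no term of total degree less than $m$. It contains $(x)^m\cE$, so $\cE/\cE_m$ is finite-dimensional.

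The torsion group $\cT/\Lambda$ acts on each $\cE/\cE_m$, which is therefore a sum of characters. Passing to the limit, we write $\lambda_i$ as a convergent sum of eigenvectors $\lambda_{i,\chi}$. These are limits of linear combinations of translates of $\lambda_i$, so they send $\Pi$ into $R$. Expanding $\det(\lambda_i(v_j))\ne0$, we find characters $\chi_1,\dots,\chi_\rho$ of $\cT$ for which the $\lambda_{i,\chi_i}$ are linearly independent.

The eigenvectors of $\cT$ in $\Frac R$ are the multiples of the monomials $q^T$ with $T\in\cT$; to see this, expand with respect to a monomial order. Let $\mathcal X$ be the group of their characters. Any eigenvector of \eqref{eq:act} is a combination of the $\lambda_{i,\chi_i}$ whose coefficients are eigenvectors. Its character thus lies in $\bigcup_i\chi_i\mathcal X$.

Apply this to $\lambda_{i,\chi_i}|\rot(a)$ for $a\in\Q^\times$. The characters $b\mapsto\chi_i(a^2b)$ lie in finitely many cosets of $\mathcal X$. Hence $b\mapsto\chi_i((a^2-a'^2)b)$ lies in $\mathcal X$ for some $a^2\ne a'^2$, and so $\chi_i\in\mathcal X$.

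Multiplying the $\lambda_{i,\chi_i}$ by monomials, we obtain $\rho$ independent elements of $\cL$. They span $\cL$, because the invariants of $\cT$ in $\Frac R$ are the constants. In particular $\cL(\Pi)\subseteq q^{-T_0}R$ for some $T_0$. If $T$ occurs in $\cL(\Pi)$, then so does $a^2T$ for every $a\in\Q^\times$. Thus $a^2T+T_0\ge0$ for all $a$, which gives $T\ge0$.
\end{proof}

\subsection{Convergence}

The next step is a version in several variables of the convergence of power series solutions of Mahler equations; compare \cite{SS}.

\begin{lemma}\label{lem:conv}
For $\lambda\in\cL$ and $v\in\Pi$, the series $\lambda(v)$ converges absolutely on $\HH$.
\end{lemma}

\begin{proof}
Let $W(x)$ be the matrix of values of a basis of $\cL$ on $v_1,\dots,v_\rho$. The element $\rot(2)$ acts on $\cL$ by a constant matrix, and on the $v_j$ by a matrix over $\cM$. After replacing $x$ by a root, we obtain
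\[
\beta\,W(x)=C\,W(x^4)\,B(x).
\]
Here $C$ is constant, while $\beta\ne0$ and the entries of $B$ are convergent power series.

Give the $x_i$ positive weights $w_i$ that are independent over $\Q$. Normalize $\beta=x^\alpha+\beta'$, where all terms of $\beta'$ have larger weight than $x^\alpha$. Let $\mathsf D$ be the operator that discards the monomials not divisible by $x^\alpha$ and divides the others by $x^\alpha$. Then $W$ is fixed by the linear operator
\[
\mathsf S(W)=\mathsf D\big(C\,W(x^4)B-\beta'W\big).
\]
Consider series all of whose terms have weight at least $m$, for $m$ large. On these, $\mathsf S$ strictly raises the lowest weight. It is also a contraction for the $\ell^1$-norm on the polydisc with radii $\eta^{w_i}$, if $\eta$ is small.

Write $W=W_0+W_1$, where $W_0$ is the polynomial part of weight less than $m$. Then $(1-\mathsf S)W_1=(\mathsf S-1)W_0$ has finite norm, and all its terms have weight at least $m$. Hence $W_1=\sum_j\mathsf S^j(\mathsf S-1)W_0$ converges near $x=0$.

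Every $\lambda(v)$ is now both a formal power series and a quotient of convergent ones, so it converges near $0$. Choose a tube $\Omega=\{|x_i|<\eta'\}\subseteq\HH$ on which the finite-dimensional space $\cL(\cF)$ converges. By \eqref{eq:gen}, each $\lambda(v)$ continues holomorphically to $\Omega$, so its Fourier series converges there. The translates of $\Omega$ under the elements $\rot(A)$ cover $\HH$, and these elements preserve $\cL(\Pi)$.
\end{proof}

\subsection{The transformation law}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemmas~\ref{lem:frame} and~\ref{lem:conv}, an $\cM$-linear map from $\cN$ to the meromorphic functions on $\HH$ is the same as a meromorphic function $\HH\to\cL$. Formula \eqref{eq:act} defines an action of the whole group $G$ on such maps. It has the form
\[
(\lambda|\ga)(\tau)=J(\ga,\tau)\lambda(\ga\tau),
\]
where $J(\ga,\tau)$ is meromorphic with values in $\mathrm{End}(\cL)$. Moreover $J(u(b),\tau)=1$, and $J(\rot(A),\tau)$ is constant.

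Define a meromorphic function $Q$ on $-\HH$ by $Q(\tau^{-1})=(\epsilon|w)(\tau)$. If the block $C$ of $\ga$ is invertible, then $\ga\in Pw\,u(C^{-1}D)$. Since $P$ fixes $\epsilon$, we get $(\epsilon|\ga)(\tau)=Q((C\tau+D)^{-1}C)$. Now let $\ga$ be arbitrary, and apply this formula to $w\,u(b)\ga$. For all $b\in\cT$ with $A+bC$ invertible, we find
\begin{equation}\label{eq:Q}
Q\Big(\big((A+bC)\tau+B+bD\big)^{-1}(A+bC)\Big)=J(\ga,\tau)\,Q\big((\ga\tau+b)^{-1}\big).
\end{equation}

Take $\ga=w$ and fix a general $\tau$. The right side of \eqref{eq:Q} is holomorphic in $b\in\mathrm{Mat}_g(\C)^d$ near $0$, with value $\epsilon|w^2=\epsilon$ at $0$. The argument on the left is $(b\tau-1)^{-1}b$, which is a local coordinate at $0$. Small invertible $b\in\cT$ form a set of uniqueness, and $-\HH$ is convex. So $Q$ extends holomorphically to a neighborhood of $0$, with $Q(0)=\epsilon$.

Since $w\,\rot(2)\in Pw$, we have $Q(X)=J(\rot(2))Q(X/4)$. The homogeneous part of degree $j$ of $Q$ therefore takes values in the $4^j$-eigenspace of $J(\rot(2))$. Hence $Q$ is a polynomial.

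Both sides of \eqref{eq:Q} are now rational in $b$, so we may substitute $b=-(\ga\tau)^*=-\ga(\tau^*)$. This gives
\[
Q\big((\tau-\tau^*)^{-1}\big)=J(\ga,\tau)\,Q\big((\ga\tau-(\ga\tau)^*)^{-1}\big).
\]
For $v\in\Pi$ put $\tilde v=Q((\tau-\tau^*)^{-1})(v)$. The last identity says that $\tilde v|_k\ga=\widetilde{v|\ga}$ for all $\ga\in G$. So $\tilde v$ is a nearly holomorphic modular form, and its holomorphic part at $\ga$ is $\epsilon(v|\ga)=v_\ga$.
\end{proof}

\section{One linear condition bounds the vanishing order}\label{sec:one}

In this section $g=1$, and we regard $\fa(\ga)$ as an ideal of $F$. A \emph{linear condition} of weight $k$ is a nonzero linear functional $\xi$ on the cuspidal part of $\FM_k$ that is invariant under a congruence subgroup and vanishes on all elements of sufficiently large order.

\begin{proposition}\label{prop:val}
Let $\xi$ be a linear condition of weight $k$. There is a constant $c$ with the following property. If $l\ge l_0$ and $\Pi\subseteq\FM_{k-l}$ is $G$-stable with $\xi(\Pi\cdot S_l)=0$, then $\ord f\le c$ for all nonzero $f\in\Pi$.
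\end{proposition}

\begin{proof}
For an index $(\ga,t)$ with $t\gg0$ and a sufficiently small $\Gamma$, let $\delta_{\ga,t}$ be the $\Gamma$-invariant formal modular form supported on the orbit of $(\ga,t)$, with coefficient $1$ at that index. Whether $\xi(\delta_{\ga,t})$ vanishes does not depend on $\Gamma$. The indices with $\xi(\delta_{\ga,t})\ne0$ form the \emph{support} of $\xi$. Choose $(\ga_0,t_0)$ of maximal height $h_0$ in the support. Then $\xi$ kills every element of order greater than $h_0$. Fix $0<\eta<1$ with $2\eta h_0<\varepsilon$.

Suppose that there are nonzero $f$ whose orders $H$ tend to infinity. We first move the leading term of $f$ close to $(1-\eta)t_0$. Let $H$ be attained at $(\ga_1,t_1)$, and put $\fa_i=\fa(\ga_i)$. Using $P$, we may assume that the second column of $\ga_i$ has entries in $\fa_i^{-1}$. We may also assume that $\fa_1$ lies in a fixed finite set and that all conjugates of $t_1$ tend to infinity. Then we can choose $\alpha^{-1}$ in the lattice $\fa_1\fa_0^{-1}$ so that all conjugates of $t'/t_0$ tend to $1-\eta$, where $t'=\alpha^2t_1$.

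Put $\fc=\alpha\fa_1\fa_0^{-1}\supseteq\cO_F$ and $\beta=\ga_1\rot(\alpha)\ga_0^{-1}$. The entries of $\beta$ lie in $\fc+\fc^{-1}=\fc$. Thus $\fa(\beta\ga)\subseteq\fc\,\fa(\ga)$ for all $\ga$, with equality for $\ga=\ga_0$. It follows that $f'=f|\beta\in\Pi$ has order
\[
\ord f'=H\Nm(\fc)^{2/d}=h(\ga_0,t')=(1-\eta+o(1))h_0,
\]
and that $c(f'_{\ga_0};t')\ne0$.

Let $\mu=t_0-t'\gg0$, and take a small $\Gamma$ that fixes $f'$. By Lemma~\ref{lem:K}(3) there is $s\in S_l^\Gamma$ with $\ord(s-\delta_{\ga_0,\mu})>\varepsilon$. Then $f'(s-\delta_{\ga_0,\mu})$ has order greater than $h_0$, so
\begin{equation}\label{eq:xi}
0=\xi(f's)=\xi(f'\delta_{\ga_0,\mu})=\sum_t c(f'_{\ga_0};t-\mu)\,\xi(\delta_{\ga_0,t}).
\end{equation}

In a nonzero term we have $t-\mu\gg0$, $\Nm(t)\le\Nm(t_0)$ and $\Nm(t-\mu)\ge\Nm(t')$. So these $t$ are bounded. Any limit of $t/t_0$ has the form $\eta+\nu$, where
\[
1\ge\Nm(\eta+\nu)^{1/d}\ge\eta+\Nm(\nu)^{1/d}\ge1 .
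\]
The equality case of Minkowski's inequality gives $\eta+\nu=1$. On the other hand, $t$ lies in a lattice that depends only on $\xi$ and $\ga_0$. Hence $t=t_0$ once $H$ is large. The sum in \eqref{eq:xi} then has exactly one nonzero term, which is a contradiction. The size required of $H$ depends only on $\xi$.
\end{proof}

\section{Application: Kudla's modularity conjecture in arbitrary signature}\label{sec:app}

In this section we prove Theorems~\ref{thm:B} and~\ref{thm:C}. As in \cite{YZZ,Kud19}, we multiply generating series by theta series by embedding $V$ in a larger Hermitian space.

\subsection{Special cycles}

Let $\mathbb D$ be the product over $\sigma$ of the spaces of maximal negative definite subspaces of $V_\sigma$, and put $H=\U(V)(\A_f)$. For a neat compact open subgroup $K\subseteq H$, the variety
\[
X_K=\U(V)(F)\backslash\mathbb D\times H/K
\]
has a canonical model over a number field. The sum $\mathcal V$ of the tautological bundles has rank $r$.

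Let $A^\bullet(X_K)$ be one of the following two theories:
\begin{itemize}
\item the Chow ring $\mathrm{CH}^\bullet(X_{K,\overline\Q})_\C$;
\item its image in $\varinjlim_{E'}H^{2\bullet}_{\mathrm{cont}}(X_{K,E'},\Q_\ell(\bullet))\otimes\C$, where $E'$ runs over number fields and we fix an embedding $\Q_\ell\subset\C$ (see \cite{Jan}).
\end{itemize}
We use only products, pullbacks and finite pushforwards. Relations are understood in $A^\bullet$, and $A^\bullet(X)$ denotes the direct limit over $K$.

Let $x\in V^g$ span a totally positive definite subspace of dimension $j$. The locus $\mathbb D_x$ orthogonal to $x$ has codimension $jr$. On the component of $X_K$ indexed by $h\in H$, let $Z(x)$ be the pushforward of the quotient of $\mathbb D_x$, multiplied by $c_r(\mathcal V^\vee)^{g-j}$. For all other $x$ put $Z(x)=0$. For $\varphi\in\cS(V_f^g)^K$, the class $Z(T,\varphi)$ is given on this component by $\sum\varphi(h^{-1}x)Z(x)$, where $x$ runs over the orbits of tuples with Gram matrix $T$. The resulting map $\varphi\mapsto Z(T,\varphi)\in A^{gr}(X)$ is $H$-equivariant.

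Let $\tilde G=\U(g,g)=\U(W)$, and let $\omega$ be the Weil representation of $\tilde G(\A_f)\times H$ on $\cS(V_f^g)$. We let $H$ act linearly, and for $\tilde G$ we use the splitting character $\chi^{\dim V}$, with $\chi$ fixed. Put $\varphi|\ga=\omega(\ga^{-1})\varphi$. Since $Z(x)$ depends only on the span of $x$, we have $\Theta(\varphi|p)=\Theta(\varphi)|_np$ for $p\in P$. So for every functional $\lambda$ on $A^{gr}(X)$, the family $\big(\lambda\Theta(\varphi|\ga)\big)_\ga$ lies in $\FM_n$. These families span a $G$-stable subspace $\Pi_V^{(g)}$.

Kudla's conjecture is the assertion $\Pi_V^{(g)}\subseteq M_n$. The transformation law under $\tilde G(F)$ then follows, since this group is generated by $G$ and its Siegel parabolic subgroup.

We also use the adelic formal modular form $\ga\mapsto\lambda\Theta(\omega(\ga)\varphi)$ on $\tilde G(\A_f)$. At a neat level $K'$ such an object is a tuple of formal modular forms, one for each class in $\tilde G(F)\backslash\tilde G(\A_f)/K'$.

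Let $U$ be a totally positive definite Hermitian space, with theta series $\theta(\phi)$ for $\phi\in\cS(U_f^g)$. Let $\iota$ be the map of Shimura varieties induced by $V\subseteq V\oplus U$. Then
\begin{equation}\label{eq:pull}
\iota^*\Theta(\varphi\otimes\phi)=\Theta(\varphi)\,\theta(\phi).
\end{equation}
This is proved as in \cite[Proposition 6.2]{Kud19}. The locus attached to $(x,y)\in V^g\oplus U^g$ meets $\mathbb D$ cleanly in $\mathbb D_x$, which is empty unless $x$ spans a totally positive definite subspace. The excess bundle is a sum of $\operatorname{rk}(x,y)-\operatorname{rk}(x)$ copies of $\mathcal V^\vee$. Now apply the excess intersection formula.

\subsection{The mixed model and the basis problem}\label{ss:mixed}

Let $V'$ be any Hermitian space of dimension at least $4g+2$, and let $S$ be a nonempty finite set of finite places. Write $V'_S=I\oplus V_0\oplus I'$, where $I$ and $I'$ are dual isotropic $E_S$-modules, free of rank $2g$. In the mixed model (see \cite{MVW}), $\omega_S$ is a space of Schwartz functions of $y\in\mathrm{Hom}(I,W_S)$ with values in the Weil representation $\omega_0$ attached to $V_0$. Let $\mu(y)$ be the pullback of the form of $W$ to $I$. We recall four facts.
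\begin{itemize}
\item The group $\tilde G_S$ acts on $y$ from the left and on the values through $\omega_0$, up to a character.
\item The group $\mathrm{GL}(I)$ acts on $y$ from the right, up to a character.
\item The center $\mathcal Z$ of the unipotent radical of the stabilizer of $I$ acts at $y$ by the character $\mu(y)$. So for every compact open set $\mathcal B$ of forms, multiplication by $1_{\mathcal B}(\mu(y))$ is given by integration over $\mathcal Z$.
\item If $y$ is invertible, the unipotent radical acts on the value at $y$ through the full Heisenberg group of $\omega_0$, hence irreducibly.
\end{itemize}

Let $\omega_S^\circ$ be the subspace of functions supported on invertible $y$. On this locus $\mu$ is a principal $\tilde G_S$-bundle. Choose a section $y(\mu)$ over a small set $\mathcal B$. The map $\Phi\mapsto(\ga^{-1}\Phi)(y(\mu))$ gives an identification
\begin{equation}\label{eq:triv}
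1_{\mathcal B}\,\omega_S\cong C_c^\infty(\tilde G_S)\otimes C^\infty(\mathcal B)\otimes\omega_0,
\end{equation}
where $\tilde G_S$ acts by left translation on the first factor. For a compact open subgroup $K'_S\subseteq\tilde G_S$ and $0\ne e\in\omega_0$, put $\psi=1_{K'_S}\otimes1_{\mathcal B}\otimes e$.

\begin{lemma}\label{lem:cyc}
The $\U(V'_S)$-translates of $\psi$ span a space containing $(\omega_S^\circ)^{K'_S}$.
\end{lemma}

\begin{proof}
The group $\mathrm{GL}(I)$ is transitive on invertible $y$, and the unipotent radical acts irreducibly on the values. So a given $K'_S$-invariant function can be matched on any one fiber of $\mu$ by an element of the span. The two then agree over a neighborhood. We cut off by functions of $\mu$ and use compactness.
\end{proof}

The following solution of the basis problem uses the doubling method, as in \cite{Boe,Li}.

\begin{lemma}\label{lem:basis}
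Let $U$ be totally positive definite of dimension $l\ge4g+2$. The theta series of the $\U(U)(\A_f)$-translates of $\omega_S^\circ\otimes\omega^S$ span the space of adelic holomorphic cusp forms of weight $l$.
\end{lemma}

\begin{proof}
In the Schr\"odinger model the elements of $\omega_S^\circ$ vanish on linearly dependent tuples, and $\omega_S^\circ$ is stable under $\tilde G_S$. So these theta series are cusp forms. It remains to show that no irreducible representation generated by a cusp form of weight $l$ is orthogonal to all of them.

Let $s$ be a factorizable vector in such a representation. Enlarge $S$ so that all data are unramified outside $S$. Take $\phi_S=\psi$ with $K'_S$ fixing $s$, and take $\phi$ standard elsewhere. Since $l>4g$, the Rallis inner product formula \cite{Li} holds with absolutely convergent integrals:
\[
\int_{[\U(U)]}\big|\langle\theta(h\phi),s\rangle\big|^2dh=\int_{\tilde G(\A)}\langle\omega(\ga)\phi,\phi\rangle\,\overline{\langle\ga s,s\rangle}\,d\ga .
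\]
The right side is an Euler product. At the real places the two matrix coefficients are proportional. At $S$ the first one is a multiple of $1_{K'_S}$. The remaining factors are quotients of local $L$-factors. So no factor vanishes.
\end{proof}

\subsection{From one relation to finite-dimensionality}

\begin{proposition}\label{prop:one}
Suppose that the Shimura variety of a space $V'$ carries a relation. Then there is a constant $c$ such that $\ord f\le c$ for all nonzero $f\in\Pi_V^{(1)}$ and all $V$ with $\dim V'-\dim V\ge\max(6,l_0(E,1))$.
\end{proposition}

\begin{proof}
Here $g=1$ and $H=\U(V')(\A_f)$. Let the relation be $\sum_tZ(t,\varphi_t)$. Its multiplicities are the values of the function
\[
\alpha(x)=\sum_{a\in E^\times}\varphi_{(ax,ax)}(ax)
\]
on the vectors $x\in V'_f$ whose norm is a totally positive element of $F$. So $\alpha\ne0$. Applying an element of $\C[H]$ to the family $(\varphi_t)$ gives another relation, provided that it does not kill $\alpha$. Choose $S$ so large that all data are unramified outside $S$, and that each $\varphi_t$ equals the standard function $\varphi_0^S$ there.

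\emph{Step 1.} We claim that $1_{\mathcal B}\alpha\ne0$ for some compact open set $\mathcal B$ of nondegenerate forms. The support of $\alpha$ is open. So it contains an $x$ whose component $x'\in I'$ generates a free module. The function $z\mapsto\alpha(zx)=\alpha(x+zx')$ on $\mathcal Z/\mathcal Z_x$ is nonzero and locally constant. It has compact support, since only finitely many $a$ contribute along this orbit.

Its Fourier transform is therefore a nonzero locally constant function on $\mathcal Z_x^\perp$. In a suitable basis, $\mathcal Z_x^\perp$ consists of the $2\times2$ forms with a prescribed diagonal entry equal to zero. The nondegenerate forms are dense in this space, which proves the claim. After subdividing, we may take $\mathcal B$ subordinate to any given open cover.

\emph{Step 2.} For small $\mathcal B$, in the model \eqref{eq:triv} we have
\[
1_{\mathcal B}\varphi_{t,S}=\sum_j h_{t,j}\otimes1_{\mathcal B}\otimes e_j
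\]
with linearly independent $e_j$. By the density theorem, the projections onto the individual $e_j$ are induced by elements of the group algebra of the unipotent radical. This holds at first for one $\mu$, and then on a neighborhood by local constancy. One of these projections does not kill $1_{\mathcal B}\alpha$. We may therefore assume that $\varphi_t=\omega(h_t)\psi\otimes\varphi_0^S$, where the $h_t\in C_c^\infty(\tilde G_S)$ are right invariant under a small $K'_S$.

Let $K'$ be the product of $K'_S$ and the standard maximal compact subgroups outside $S$, with idempotent $e_{K'}$. On adelic formal modular forms define
\[
\tilde\xi(\tilde f)=\sum_t c\big((h_te_{K'}\tilde f)(1);t\big).
\]
The series $\sum_{a\in E^\times}\varphi(ax)q^{(ax,ax)}$ obeys the same formal rules as $\Theta(\varphi)$. For $\varphi=\psi\otimes\varphi_0^S$ it gives a cuspidal adelic formal modular form on which $\tilde\xi$ takes the value $\alpha(x)$. So $\tilde\xi$ is nonzero on cuspidal elements.

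\emph{Step 3.} The relation says that $\tilde\xi$ kills the generating series of $\psi\otimes\varphi_0^S$, and hence those of its $H$-translates. At an unramified place, the $K'_v$-invariant vectors of $\omega_v$ are spanned by the $H_v$-translates of the standard function; this is a theorem of Howe \cite[Theorem 10.2]{How}, see also \cite[Chapter 5]{MVW}. Together with Lemma~\ref{lem:cyc}, it shows that $\tilde\xi$ kills the generating series of all $H$-translates of $\omega_S^\circ\otimes\omega^S$.

By the classification of Hermitian spaces, $V'\cong V\oplus U$ with $U$ totally positive definite of some dimension $l$. By Witt's theorem we can move $I$ into $U_S$. Then \eqref{eq:pull} and Lemma~\ref{lem:basis} show that $\tilde\xi$ kills the product of any generating series for $V$ with any adelic cusp form of weight $l$.

After a translation by $\tilde G(\A_f)$, the restriction $\xi$ of $\tilde\xi$ to the identity component is a linear condition, and it does not depend on $V$. Taking cusp forms supported on the identity component, we get $\xi(\Pi_V^{(1)}\cdot S_l)=0$. Now apply Proposition~\ref{prop:val}.
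\end{proof}

To pass to higher genus, we use the theta decomposition of \cite{Zha,Liu}. Embed $\SL_2(F)$ in $G$ through the first coordinate. Let $m$ be totally positive definite of size $g-1$, and write $V=V_1\oplus V_2$, where $V_1$ has Gram matrix $m$. A matrix $T$ with lower right block $m$ corresponds to a pair $(x_1,t)$ with $x_1\in V_1$ and $t=\det T/\det m$.

Group the tuples $x\in V^g$ according to their last $g-1$ entries. This writes $Z(T,\varphi)$ as a finite sum of pushforwards of special cycles of genus $1$ for $V_2$. The group $\SL_2(F)$ acts on the first variable of $\varphi$ through $\cS(V_{1,f})\otimes\cS(V_{2,f})$. So for each $f\in\Pi_V^{(g)}$ there are linearly independent $\phi_i\in\cS(V_{1,f})$ and elements $f^i\in\Pi_{V_2}^{(1)}$ with
\begin{equation}\label{eq:theta}
c(f_\kappa;T)=\sum_i(\phi_i|\kappa)(x_1)\,c(f^i_\kappa;t)\qquad(\kappa\in\SL_2(F)).
\end{equation}
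If $V$ does not represent $m$, these coefficients vanish.

\begin{proposition}\label{prop:fin}
For $V$ as in Proposition~\ref{prop:one} and every $g$, the order is bounded on the nonzero cuspidal elements of $\Pi_V^{(g)}$.
\end{proposition}

\begin{proof}
We use reduction theory, in the spirit of \cite{BR,Raum}. Let $g\ge2$, and let $h=\ord f$ be attained at $(\ga,T)$. Apply Minkowski's theorem to the dual of $\Lambda_\ga$. It gives a primitive $\cO_E$-sublattice of $\Lambda_\ga$ of rank $g-1$ and covolume $\ll h^{d(g-1)}$.

The group $G(\cO)$ has finitely many orbits on isotropic flags. So we may assume that this sublattice spans the last $g-1$ coordinates, and that $\ga$ lies in one of finitely many fixed cosets $G(\cO)\ga_j$. The lower right block $m$ of $T$ then satisfies $\Nm(\det m)\ll h^{d(g-1)}$.

Apply \eqref{eq:theta} to $f|\ga$. Some $f^i$ is nonzero, so it has a nonzero coefficient at an index $(\kappa,t')$ of height at most $c$. The $\phi_i|\kappa$ are independent and $V_1$ is dense in $V_{1,f}$. Hence $c(f_{\ga\kappa};T')\ne0$ for some $T'$ with block $m$ and determinant $t'\det m$. It follows that
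\[
h^{dg}\le h(\ga\kappa,T')^{dg}\ll\Nm(\det m)\,h(\kappa,t')^d\ll c^dh^{d(g-1)},
\]
with constants depending only on $E$ and $g$. Thus $h\ll c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The proof applies to both theories $A^\bullet$. Assume (1), and let $U$ be totally positive definite of large dimension $l$. By \eqref{eq:pull} and Lemma~\ref{lem:basis}, the space $\Pi_V^{(g)}\cdot S_l$ lies in the cuspidal part of $\Pi_{V\oplus U}^{(g)}$. By Proposition~\ref{prop:fin} and Subsection~\ref{ss:ord}, its invariants under any $\Gamma$ are finite-dimensional.

Theorem~\ref{thm:A} now shows that $\Pi_V^{(g)}$ consists of quasimodular forms. Multiplying by a nonzero cusp form, we also see that $(\Pi_V^{(g)})^\Gamma$ is finite-dimensional. Taking for $\Gamma$ a group that fixes $\varphi$, we conclude that the coefficients of $\Theta(\varphi)$ span a finite-dimensional space. This proves (3), which contains (2).

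Assume (2). Let $n$ be large and let $\varphi$ be the characteristic function of a lattice. The effective cycles $Z(t,\varphi)$ are nonzero for $t$ in infinitely many classes modulo $\Nm_{E/F}E^\times$. Cycles from different classes have no common component, so a linear dependence among their classes is a relation.
\end{proof}

\subsection{Removing the non-holomorphic terms}

Consider the following property of the theory $A^\bullet$.
\begin{quote}
(N) For all $V$ and $K$, every Hecke operator with rational coefficients that acts as zero on $H^\bullet(X_K(\C),\Q)$ acts nilpotently on $A^r(X_K)$.
\end{quote}

We use the following criterion, which goes back to Kudla--Rallis \cite[Section 10]{BMM}. Let $\pi$ be a cuspidal representation of $\U(V)$ and let $a>1$ be an integer. Suppose that the partial standard $L$-function of $\pi$ is holomorphic for $\operatorname{Re}s>\frac{a+1}2$ and has a pole at $\frac{a+1}2$. Then, up to a twist, $\pi$ is the theta lift of a cuspidal representation of a unitary group in at most $n-a$ variables.

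\begin{theorem}\label{thm:N}
Assume {\rm(N)}. Then $\Pi_V^{(g)}$ consists of quasimodular forms for all $V$ and $g$. If $r_\sigma=0$ for some $\sigma$, then it consists of modular forms.
\end{theorem}

\begin{proof}
Let $n$ be large, and let $Z=Z(t,\varphi)$ be nonzero with $\varphi\ge0$ and $t\gg0$. Let $\mathsf T$ be the Hecke operator of $h=\mathrm{diag}(\varpi,1,\dots,1)$ at a split place. For a general $x$ of norm $t$, the vectors $h^jx$ are unbounded modulo scalars. So the effective cycles $\mathsf T^jZ$ involve infinitely many components, and are therefore linearly independent as cycles. By (N) and the Cayley--Hamilton theorem, a nonzero polynomial in $\mathsf T$ kills the class of $Z$. This is a relation, and the first assertion follows from Theorem~\ref{thm:B}.

Now let $r_\sigma=0$ for some $\sigma$, and suppose that $\Pi_V^{(1)}\not\subseteq M_n$. After multiplying by a cusp form and enlarging $V$, we may assume that $n$ is large and that some cuspidal element of $\Pi_V^{(1)}$ is not modular.

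The nearly holomorphic completions define an equivariant map from $\cS(V_f)$ to automorphic forms on $\U(1,1)$ with values in $A^r(X)$. By assumption it has a nonzero projection to a cuspidal representation $\varrho$ with lowest weights $n-2j_\sigma\ge1$, where some $j_\sigma$ is positive. By the unramified theta correspondence \cite{How}, some $A^r(X_K)$ then contains an eigenvector for almost all Hecke operators, with the Satake parameters of
\begin{equation}\label{eq:par}
\big(\mathrm{BC}(\varrho)\otimes\chi'\big)\boxplus|\cdot|_E^{\frac{n-3}2}\boxplus|\cdot|_E^{\frac{n-5}2}\boxplus\dots\boxplus|\cdot|_E^{-\frac{n-3}2}
\end{equation}
or of its dual. Here $\mathrm{BC}$ is base change to $\mathrm{GL}_2(\A_E)$ \cite{Rog}, and $\chi'$ is a unitary character.

By (N), this system of eigenvalues occurs in $H^\bullet(X_K(\C),\C)$. As $X_K$ is compact, Matsushima's formula gives a cuspidal representation $\pi$ of $\U(V)$ with these eigenvalues and with infinitesimal character $\{\frac{n-1}2,\frac{n-3}2,\dots,-\frac{n-1}2\}$ at every real place.

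By \eqref{eq:par}, the rightmost pole of the partial $L$-function of $\pi$ is at $s=\frac{n-1}2$. So $\pi$ is, up to a twist, a theta lift from a unitary group in at most two variables. Base change is known for these groups \cite{Rog}, and the theta correspondence respects Satake parameters and infinitesimal characters \cite{Prz}. Hence there is an isobaric representation of $\mathrm{GL}_n(\A_E)$ that matches $\pi$ almost everywhere and has the infinitesimal character of $\pi$.

By Jacquet--Shalika \cite{JS} it equals \eqref{eq:par} or its dual. The two exponents of the first summand at $\sigma$ must then be $\pm\frac{n-1}2$. But they differ by $n-2j_\sigma-1$, so all $j_\sigma$ vanish. This contradiction proves $\Pi_V^{(1)}\subseteq M_n$ for all $V$.

Finally let $f\in\Pi_V^{(g)}$ be cuspidal. We know that it converges. In \eqref{eq:theta} the $f^i$ are modular forms, so the transformation law of Jacobi theta series gives $f_1|_n\kappa=f_\kappa$ for $\kappa\in\SL_2(F)$. This holds for all cuspidal $f$, and $P$ and $\SL_2(F)$ generate $G$. So $f$ is modular. For an arbitrary $f$, we apply this to its product with a nonzero cusp form and cancel the cusp form.
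\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
It suffices to verify (N). The Hochschild--Serre spectral sequence \cite{Jan} gives a finite Hecke-stable filtration of continuous \'etale cohomology. Its graded pieces are subquotients of the Galois cohomology of $H^\bullet(X_{K,\overline\Q},\Q_\ell(r))$. This proves (N) in case (1). In case (2), a homologically trivial endomorphism of a finite-dimensional Chow motive is nilpotent, by \cite[Proposition 7.5]{Kim}.
\end{proof}

\begin{remark}
Let the varieties $X_K$ be projective. For $r=1$, property (N) holds for Chow groups because the N\'eron--Severi group and the Picard variety are controlled by $H^2$ and $H^1$. For general $r$ it also follows from the injectivity of the Abel--Jacobi map, which is needed only in codimension $r$.
\end{remark}

\end{document}
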